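\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\CC{\mathbb C}\def\PP{\mathbb P}\def\QQ{\mathbb Q}\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}\def\TT{\mathbb T}
\def\cC{\mathcal C}\def\cO{\mathcal O}\def\cW{\mathcal W}
\def\fg{\mathfrak g}\def\fs{\mathfrak s}\def\fe{\mathfrak e}
\def\fsl{\mathfrak{sl}}\def\fso{\mathfrak{so}}\def\fM{\mathfrak M}
\def\fin{\mathrm{fin}}

\title{Rational points on linear sections of the spinor tenfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The smooth codimension four linear sections of the spinor tenfold are prime Fano sixfolds with three moduli, and the general one has a finite automorphism group. We prove Manin's conjecture over $\QQ$, with Peyre's constant and no exceptional set, for every such section that contains no $\PP^3$. This includes all the smooth GIT-stable sections. The problem lies exactly on the square-root barrier of the circle method. We write the number of points as an average of the theta function of $E_6$ over an expanding torus, and we evaluate this average through Ratner's theory. The linear spaces on the section control the excursions of the torus into the cusps.
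\end{abstract}

\maketitle

\section{Introduction}

The geometry of the linear sections of the spinor tenfold $X\subset\PP(\Delta_+)=\PP^{15}$ was investigated by Kuznetsov \cite{Kuz}, and then by Liu and Manivel \cite{LM}. This article is about their arithmetic. We write $X_K=X\cap\PP(K^\perp)$, where $K$ is a subspace of the dual half-spin representation $\Delta_-$.

\smallskip
Codimension four is the first case with moduli. Here $X_K$ is a Fano sixfold of Picard rank one and index four, whose automorphism group is finite for general $K$. These sixfolds form a locally complete family, and the main result of \cite{LM} identifies their GIT moduli space with the moduli space $\PP(2,3,5,6)$ of Kummer surfaces.

\smallskip
Suppose that $K$ is defined over $\QQ$. The conjecture of Manin \cite{FMT,BM}, as refined by Peyre \cite{Pey}, predicts the number of rational points of bounded height on $X_K$, after removal of a possible exceptional set. There are two classical approaches to it in Picard rank one. Harmonic analysis and ergodic theory treat flag varieties and many equivariant compactifications \cite{FMT,CLT,GMO}, but they need a group acting with a dense orbit. The circle method treats complete intersections in many variables \cite{Bir,RM}, but $X_K$ is cut out by ten quadrics in $\PP^{11}$, in which it has codimension five. Neither approach applies to the general $X_K$, and we know of no earlier asymptotic formula for it. Our main result is the following.

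\medskip\noindent{\bf Theorem.} {\it Let $X_K$ be a smooth codimension four linear section of the split spinor tenfold over $\QQ$, which contains no $\PP^3$ over $\CC$. Let $H$ be the height defined by any continuous adelic metric on $\cO(1)$. Then
$$\#\{x\in X_K(\QQ),\ H(x)\le B\}\ \sim\ \frac14\,\tau_H(X_K)\,B^4\qquad(B\to\infty),$$
where $\tau_H(X_K)>0$ is Peyre's Tamagawa number. Moreover these points equidistribute in the adelic space of $X_K$ with respect to the Tamagawa measure.}

\medskip
The hypothesis holds outside a subset of codimension two of the Grassmannian, and in particular for all smooth GIT-stable sections (Lemma \ref{stable}). Some such hypothesis is needed, since a rational $\PP^3$ carries $\gg B^4$ points by itself. We also obtain the conjecture for the general sections of codimension at most three (Corollary \ref{small}). We do not treat the sections that contain a $\PP^3$, nor those of codimension five or more, and the method gives no error term.

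\smallskip
There are about $B^8$ integral pure spinors of size $B$. We detect the four linear equations by additive characters, so we have to integrate an exponential sum over these spinors on a four-dimensional torus. Square-root cancellation would bound this sum by $B^4$, which is also the size of the main term. Hence estimating the sum by its absolute value cannot be enough; see \cite{BMW} for a discussion of this barrier.

\smallskip
We use the grading $\fe_6=\Delta_+\oplus(\fso_{10}\times\CC)\oplus\Delta_-$ instead. The pure spinors index the Fourier expansion of the theta function of $E_6$, the spherical vector of the minimal automorphic representation. So the exponential sum is $B^4$ times a function of mean zero on $E_6(\RR)/E_6(\ZZ)$, evaluated along an expanding translate of the torus. We show that these translates equidistribute (Proposition \ref{equi}). The function is unbounded, and the main difficulty is to control the cusps. This comes down to a table of ranks, which we read off from the linear spaces on $X_K$ (Proposition \ref{ranks}). One cusp is exactly critical, and it has to be, since it produces the main term. We prove that it produces nothing else (Proposition \ref{tail}).

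\smallskip
The general strategy goes back to the work of Eskin, Margulis and Mozes on the Oppenheim conjecture \cite{EMM1,EMM2}, and to that of Marklof on theta sums \cite{Mar}. It was recently pursued in \cite{KMW}, and for systems of quadratic forms by Kim and Yeon \cite{KY}. Getz used minimal representations to count points on quadrics \cite{Get}. Our height function is of the type introduced in \cite{EM}. The idea of treating a critical exponent by an avoidance estimate appears in \cite{EMM2,Kim}, and our estimate uses the determinant method of \cite{BP}. The use of Kempf's theorem for equidistribution follows \cite{Yan}.

\smallskip
Section 2 contains the geometry and the Lie theory. Section 3 introduces the theta function, and Section 4 deals with the cusps. Equidistribution is proved in Section 5 and the points are counted in Section 6. An Appendix derives from the literature the two properties of the theta function that we use.

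\section{The spinor tenfold and $E_6$}

All the groups and representations are split, with their Chevalley $\ZZ$-structures. The statements of this section are over $\CC$.

\subsection{Linear sections}
We refer to \cite{Kuz} and \cite[Section 2]{LM} for the following facts. The dual spinor tenfold $X^\vee\subset\PP(\Delta_-)$ parametrizes the pure spinors of $\Delta_-$. It is the base locus of the quadratic map $\gamma(\alpha)=\gamma(\alpha,\alpha)$, where $\gamma:S^2\Delta_-\to V_{10}$ is the transpose of Clifford multiplication. The vector $\gamma(\alpha)$ is isotropic and annihilates $\alpha$. For a nonzero isotropic vector $v$, the space $S_v=\{\alpha\in\Delta_-,\ v\alpha=0\}$ has dimension eight, and its pure spinors form a quadric.

There are two families of $\PP^3$'s on $X$. The first one, of dimension $14$, consists of the hyperplanes in the spaces $\PP(V_{10}\,y)\simeq\PP^4$, for $[y]\in X^\vee$. The second one, of dimension $13$, consists of the spaces $\PP(v_1v_2\Delta_+)$, for $\langle v_1,v_2\rangle$ an isotropic plane. If $\dim K\le4$, the section $X_K$ is smooth of the expected dimension if and only if $K$ contains no pure spinor.

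We call a four-dimensional $K$ {\it admissible} if it contains no pure spinor and $X_K$ contains no $\PP^3$.

\begin{lemma}\label{stable}
The non-admissible subspaces form a closed subset of $G(4,\Delta_-)$ of codimension at least two. If $X_K$ is smooth and $K$ is GIT-stable, then $K$ is admissible.
\end{lemma}

\proof To contain a given pure spinor imposes $12$ conditions on $K$, and for $X_K$ to contain a given $\PP^3$ imposes $16$. This gives the first claim.

If $X_K$ contains $\PP(v_1v_2\Delta_+)$, the isotropic plane defines a one-parameter subgroup with weights $(1^4,0^8,(-1)^4)$ on $\Delta_-$, and $K$ lies in the nonnegative part. If $X_K$ contains a hyperplane of $\PP(V_{10}\,y)$, then $y$ defines one with weights $(5,1^{10},(-3)^5)$, and $K$ meets the positive part in dimension at least three. In both cases $\det K$ has only nonnegative weights, so $K$ is not stable. \qed

\medskip
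From now on $K$ is admissible. We let $m=\dim\gamma(S^2K)\le10$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item For $v\ne0$ isotropic, $\dim(K\cap S_v)\le1$.
\item For $y\in\Delta_-$ pure, $\dim\gamma(K,y)\ge2$.
\item No isotropic plane satisfies $v_1v_2K=0$.
\item $m\ge5$.
\end{enumerate}
\end{lemma}

\proof A line in $\PP(S_v)$ contains a pure spinor, whence (1). If $\dim\gamma(K,y)=r$, then $X_K\cap\PP(V_{10}\,y)$ has dimension $4-r$, whence (2). If $v_1v_2K=0$, then $X_K$ contains $\PP(v_1v_2\Delta_+)$, whence (3). By (1), the morphism defined by $\gamma$ on $\PP(K)$ is injective. An injective morphism from $\PP^3$ to $\PP^{m-1}$ given by quadrics requires $m\ge5$, since for $m=4$ it would have degree eight. \qed

\subsection{A grading of $\fe_6$}
Let $G$ be simply connected of type $E_6$, with simple roots $\alpha_i$ and fundamental weights $\omega_i$ numbered as in Bourbaki. The Dynkin diagram is thus the chain $1,3,4,5,6$, with $2$ attached to $4$. We write $i\sim j$ for adjacent vertices. The coweight $Z=\omega_1^\vee$ defines the grading
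$$\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1=\Delta_+\oplus(\fso_{10}\times\CC)\oplus\Delta_-.$$
In particular $K$ is an abelian subalgebra of $\fg$. We let $a_t=\exp(tZ)$, and $n(\alpha)=\exp\alpha$ for $\alpha\in\Delta_-$, so that $a_tn(\alpha)=n(e^t\alpha)a_t$.

Let $W_i$ be the $i$-th fundamental representation, and $\cC_i\subset W_i$ the orbit of a highest weight vector. We have $W_2=\fg$ and, indicating the eigenvalues of $Z$,
$$W_1=V_{10}(-\tfrac23)\oplus\Delta_+(\tfrac13)\oplus\CC(\tfrac43),\qquad
W_6=\CC(-\tfrac43)\oplus\Delta_-(-\tfrac13)\oplus V_{10}(\tfrac23).$$
We normalize $\gamma$ so that
$$n(\alpha)(z,y,v)=\big(z,\ y+z\alpha,\ v+2\gamma(\alpha,y)+z\gamma(\alpha)\big)\quad\text{in }W_6.$$
The points of $\cC_6$ with $z\neq0$ are the $z(1,\delta,\gamma(\delta))$, for $\delta\in\Delta_-$. The points of $\cC_1$ or $\cC_6$ that lie in $\Delta_\pm$ are the pure spinors, and those in $V_{10}$ are the isotropic vectors. Finally, the points of $\cC_3$ are the Pl\"ucker vectors of the two-dimensional linear spaces in $\cC_1\cup\{0\}$. Those of $\cC_5$ and $\cC_4$ correspond in the same way to the linear spaces of dimension two and three in $\cC_6\cup\{0\}$ \cite{LaM}.

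\begin{prop}\label{ranks}
Let $w\in\cC_i$ be an eigenvector of $Z$ with eigenvalue $\nu\le0$. Then $\dim(K\cdot w)\ge r_\nu$, where the possible pairs $(\nu,r_\nu)$ are as follows:
$$\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|c}
i&(\nu,r_\nu)&b_i\\ \hline
1&(-\frac23,3)&16/50\\
2&(-1,4),\ (0,1)&22/50\\
3&(-\frac43,3),\ (-\frac13,2)&30/50\\
4&(-2,4),\ (-1,2),\ (0,1)&42/50\\
5&(-\frac53,4),\ (-\frac23,2)&30/50\\
6&(-\frac43,4),\ (-\frac13,2)&17/50
\end{array}$$
\end{prop}

The last column will be explained after the proof.

\proof For $i=1$ use Lemma \ref{basic}(1). For $i=6$, the case $\nu=-\frac43$ is clear and the case $\nu=-\frac13$ is Lemma \ref{basic}(2).

Let $i=2$. If $\nu=-1$, then $w\in\Delta_+$ is pure and its centralizer in $\Delta_-$ is $V_{10}\,w$. This space consists of pure spinors, so it meets $K$ trivially. If $\nu=0$, then $w=v_1\wedge v_2$ for an isotropic plane, and Lemma \ref{basic}(3) applies.

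In the other cases $w$ represents a graded linear space $U$, and $\alpha w=0$ implies $\alpha U\subset U$. If $w'\in U$ is an eigenvector of lowest eigenvalue $\nu'$, we deduce that
$$\dim(K\cdot w)\ge\dim(K\cdot w')-\dim U_{\nu'+1}.$$
For $i=3$, this gives the bounds $3$ and $2$. For $i=4,5$, suppose first that $U$ contains $(1,0,0)$. Then $U\subset\CC\oplus\Delta_-$, and $\alpha U\subset U$ forces $\alpha$ to lie in $U\cap\Delta_-$, hence to be zero or pure. This gives $(-2,4)$ and $(-\frac53,4)$. Otherwise $U\subset\Delta_-\oplus V_{10}$. Then either $U\subset\Delta_-$ and the bound is $2$, or $i=4$, $\nu=0$, $\dim(U\cap V_{10})=1$ and the bound is $1$. \qed

\medskip
We put $r_\nu=0$ for $\nu>0$, and $s_i=1/b_i$. The numbers $b_i$ have been chosen so that
\begin{equation}\label{num}
r_\nu+s_i\nu>0\ \text{ for every eigenvalue }\nu\text{ on }W_i,\qquad
\sum_{j\sim i}b_j\le\frac{59}{60}\cdot2b_i .
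\end{equation}

\subsection{Invariant vectors}
The next statement will show that our torus is not trapped in a proper subgroup.

\begin{prop}\label{invariant}
Let $p\ne0$ be a vector in a finite-dimensional representation of $G$. If $Kp=0$ and $Zp=\nu p$ with $\nu\le0$, then $p$ is fixed by $G$.
\end{prop}

\proof Suppose first that the orbit $Gp$ is not closed, which is automatic if $\nu<0$. Kempf \cite[Theorem 3.4 and Corollary 3.5]{Kem} attaches to $p$ a parabolic subgroup $P$, defined by the one-parameter subgroups that drive $p$ fastest, relative to their length, to the closed orbit in $\overline{Gp}$. Every maximal torus of $P$ contains such an optimal subgroup $\lambda$. Moreover $P$ contains the stabilizer of $p$, and that of the line $\CC p$ if the closed orbit is $\{0\}$. So its Lie algebra contains $K$ and $Z$.

Choose the torus so that its Lie algebra contains $Z$. If $\nu=0$, adding a multiple of $Z$ to $\lambda$ does not change its action on $p$, so $(\lambda,Z)=0$ by optimality. If $\nu<0$, then $\lambda$ is a positive multiple of the point closest to the origin in the convex hull of the weights of $p$, so $(\lambda,Z)<0$. Now write $\lambda=\sum c_i\omega_i$ with $c_i\ge0$, for a Borel subgroup of $P$. There is an $i$ with $c_i>0$ and $\omega_i(Z)\le0$. The corresponding highest weight line is preserved by $P$, hence killed by the nilpotent elements of $K$. This contradicts Proposition \ref{ranks}.

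So $Gp$ is closed. By Matsushima's criterion the stabilizer $\fs\subset\fg$ of $p$ is reductive, and it contains $Z$ and $K$. Each simple ideal of $\fs$ that meets $\fg_1$ inherits a grading of Hermitian symmetric type. Let $\rho_j$ be the rank of this symmetric space, and $d_j$ the Dynkin index of the ideal in $\fg$. A general element of $\fs_1=\fs\cap\fg_1$ belongs to an $\fsl_2$ of index $\sum d_j\rho_j$ in $\fg$. But this index is $1$ for the pure spinors and $2$ for the other nonzero elements of $\fg_1$. Hence $\sum d_j\rho_j\le2$, and the long root vectors in $\fs_1$ of an ideal with $d_j=1$ are pure.

Since $\PP(K)\subset\PP(\fs_1)$ contains no pure spinor, the pure locus of $\PP(\fs_1)$ cannot have codimension at most three. We go through the cases.
\begin{itemize}
\item One ideal, $d=\rho=1$. Then all of $\PP(\fs_1)$ is pure.
\item Two ideals, necessarily $\fsl_{a+1}$ and $\fsl_{b+1}$, with $a\ge b$ and $a+b\le6$. The pure locus contains $\PP^{a-1}$, of codimension $b\le3$.
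\item One ideal, $d=2$, $\rho=1$. It is $\fsl_{a+1}$ with $a\ge4$, so it contains an $\fsl_5$ of index two. As $W_1$ has index six, we get a $27$-dimensional $\fsl_5$-module of index $12$. The nontrivial irreducible modules that can occur have dimensions $5,10,15,24$ and indices $1,3,7,10$. So the index is at most $10$, a contradiction.
\item One ideal, $d=1$, $\rho=2$. Unless $\fs=\fg$, the long root vectors form a quadric hypersurface, or $G(2,5)\subset\PP^9$, or $\PP^1\times\PP^{a-1}\subset\PP^{2a-1}$. In the last case the ideal is $\fsl_{a+2}$, and $a\le4$ because $\fe_6$ contains no $\fsl_7$. The codimension is always at most three.
\end{itemize}
Therefore $\fs=\fg$. \qed

\section{The theta function}

From now on $K$ is defined over $\QQ$. We let $\Gamma=G(\ZZ)$ and $Y=G(\RR)/\Gamma$. Each $W_i(\RR)$ gets a Euclidean norm that is invariant under the standard maximal compact subgroup, and for which the weight spaces are orthogonal.

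\subsection{Heights of lattices}
For $g\in G(\RR)$, put
$$h_i(g)=\max\big\{\|gw\|^{-1},\ w\in\cC_i\cap W_i(\ZZ)\big\},\qquad
F=\sum_{i=1}^6h_i^{s_i},\qquad M=h_6^3+F^{24/25}.$$
These are functions on $Y$, and $h_i\le F^{b_i}$. Note that $s_6<3$, so $h_6^3$ is not controlled by $F$.

\begin{lemma}\label{reduction}
The function $F$ is proper, and:
\begin{enumerate}
\item $h_i\gg1$, and $\|gw\|\gg h_i(g)^{-1}$ for every nonzero $w\in W_i(\ZZ)$;
\item $\prod_{j\sim i}h_j\ll h_i^2$;
\item if two non-proportional vectors of $W_i(\ZZ)$ satisfy $\|gw\|\le C/h_i(g)$, then $h_i(g)^2\ll C\prod_{j\sim i}h_j(g)$.
\end{enumerate}
\end{lemma}

\proof By reduction theory we may suppose that the Iwasawa decomposition $g=kan$ has $n$ bounded and $a^{\alpha_j}\le2/\sqrt3$ for all $j$. Then $ana^{-1}$ is bounded, so $\|gw\|\asymp\|aw\|$. For $w\ne0$ integral this is $\gg a^{\omega_i}$, and it is $\gg a^{\omega_i-\alpha_i}$ unless $w$ is on the highest weight line. Hence $h_i\asymp a^{-\omega_i}$ and $a^{-\alpha_i}\asymp h_i^2/\prod_{j\sim i}h_j$. All the claims follow. \qed

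\subsection{Sums over pure spinors}
Let $\hat X\subset\Delta_+\setminus\{0\}$ be the cone over $X$, and $\hat X_\ZZ$ the set of its integer vectors. We write $d(x)$ for the content of $x$, and we put $\sigma_2(d)=\sum_{j|d}j^2$ and $e(z)=e^{2\pi iz}$. Throughout, $B=e^t$.

The Eisenstein series $\sum\|gw\|^{-s}$, summed over the primitive integer vectors of $\cC_1$ up to sign, continues meromorphically in $s$ and is regular at $s=3$. Its value $\theta(g)$ at that point is the spherical vector of the minimal automorphic representation \cite{GRS,GMV}. The following properties are derived in the Appendix.

\begin{prop}\label{theta}
The function $\theta$ is integrable on $Y$, and $|\theta|\ll M$. For $\alpha\in\Delta_-(\RR)$,
$$\theta(a_tn(\alpha))=\theta_0(t)+B^{-4}\sum_{x\in\hat X_\ZZ}\sigma_2(d(x))\,J(x/B)\,e(\langle x,\alpha\rangle).$$
Here $J(x)$ is a positive multiple of $\mathrm K_1(2\pi\|x\|)/\|x\|$, where $\mathrm K_1$ is the Bessel function.
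\end{prop}

\begin{coro}\label{Phi}
Let $f\in C_c^\infty(\Delta_+(\RR)\setminus\{0\})$. There is a continuous integrable function $\Phi$ on $Y$, of mean zero, such that $|\Phi|\ll M$ and
$$S(\alpha):=\sum_{x\in\hat X_\ZZ}\sigma_2(d(x))\,f(x/B)\,e(\langle x,\alpha\rangle)=B^4\,\Phi(a_tn(\alpha)).$$
\end{coro}

\proof Since $J$ is smooth and positive outside the origin, $f/J$ is the Fourier transform of a Schwartz function $\varphi$ on $\Delta_-(\RR)$, of integral zero. Put $\Phi(g)=\int\varphi(\beta)\theta(n(\beta)g)\,d\beta$. The identity follows from $n(\beta)a_tn(\alpha)=a_tn(\alpha+\beta/B)$. The bound holds because $M(n(\beta)g)/M(g)$ is bounded by a polynomial in $\|\beta\|$. \qed

\section{Excursions into the cusps}

Let $\TT=K(\RR)/K(\ZZ)$, and let $I\subset K(\RR)$ be a fundamental cube centered at the origin. Both have volume one. In order to impose congruence conditions later on, we fix $\xi\in\Delta_-(\QQ)$ and put
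$$g_t(\alpha)=a_tn(\xi+\alpha),\qquad\alpha\in K(\RR).$$
The image of $g_t(\alpha)$ in $Y$ only depends on the class of $\alpha$ in $\TT$. Implied constants may depend on $K$ and $\xi$. We will often use that
\begin{equation}\label{cocycle}
a_un(\beta)g_t(\alpha)=g_{t+u}(\alpha+e^{-t}\beta).
\end{equation}

\subsection{Contraction}
We say that $w=(z,y,v)\in\cC_6(\RR)$ is {\it $u$-resonant} if $z\ne0$ and $\|y/z+\beta\|\le e^{-u/2}$ for some $\beta\in I$.

\begin{lemma}\label{contraction}
There is an $\eta>0$ such that for all $u\ge0$ and $w\in\cC_i(\RR)$,
$$\int_I\|a_un(\beta)w\|^{-s_i}d\beta\ll e^{-\eta u}\|w\|^{-s_i}.$$
For $i=6$ we also have $\int_I\|a_un(\beta)w\|^{-3}d\beta\ll\|w\|^{-3}$. This last bound can be multiplied by $e^{-u/2}$ if $w$ is not $u$-resonant.
\end{lemma}

\proof Let $|w|=\max_\nu\|w_\nu\|$, where the $w_\nu$ are the components of $w$ in the eigenspaces of $Z$. For fixed $\beta$, the function $u'\mapsto\log|a_{u'}n(\beta)w|$ is convex and piecewise linear on $[0,u]$, and its slopes are eigenvalues of $Z$. Let $u_\nu(\beta)$ be the length of the interval on which the slope is $\nu$. Then
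$$\|a_un(\beta)w\|\asymp\|w\|\exp\Big(\sum_\nu\nu\,u_\nu(\beta)\Big).$$
Given integers $l_\nu\ge0$, let $D$ be the set of $\beta\in I$ such that $\lfloor u_\nu(\beta)\rfloor=l_\nu$ for all $\nu$. We claim that
\begin{equation}\label{itinerary}
\mathrm{vol}(D)\ll\exp\Big(-\sum_\nu r_\nu l_\nu\Big).
\end{equation}
Put $t_\nu=\sum_{\mu<\nu}l_\mu$. It is enough to show that the part of $D$ in a ball of radius $e^{-t_\nu}$ can be covered by $O(e^{(4-r_\nu)l_\nu})$ balls of radius $e^{-t_\nu-l_\nu}$. This is trivial if $r_\nu=0$, or if $l_\nu\le3C$ for a large constant $C$ to be chosen.

Otherwise put $t'=t_\nu+C$. After a bounded subdivision, we may work in a ball of radius $e^{-t'}$ centered at some $\beta_0\in D$. Rescale $w'=a_{t'}n(\beta_0)w$ so that $\|w'_\nu\|=1$. The slope at $\beta_0$ equals $\nu$ during a time at least $C-O(1)$ on both sides of $t'$, so the other components of $w'$ are $O(e^{-C})$. For $\beta=\beta_0+e^{-t'}\delta$ with $\|\delta\|\le1$, the vector $a_{t'}n(\beta)w$ is proportional to $n(\delta)w'$. The $\nu$-component of $n(\delta)w'$ is bounded. Its $(\nu+1)$-component is a polynomial map $P(\delta)$, which differs from $\delta\mapsto\delta\cdot w'_\nu$ by a polynomial with coefficients $O(e^{-C})$.

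By compactness, $w'_\nu$ is as close as we like to an eigenvector in $\cC_i$ when $C$ is large. By Proposition \ref{ranks}, we can therefore fix $C$ so that $P$ is uniformly bi-Lipschitz along the translates of some $r_\nu$-dimensional subspace of $K(\RR)$. If $\beta\in D$, the slope at $\beta$ is still $\nu$ at time $t_\nu+l_\nu-O(1)$, so $\|P(\delta)\|\ll e^{-l_\nu}$. Such $\delta$ are covered by $O(e^{(4-r_\nu)l_\nu})$ balls of radius $e^{-l_\nu}$. This proves (\ref{itinerary}).

We deduce that for any fixed $s>0$,
$$\int_I\|a_un(\beta)w\|^{-s}d\beta\ll\|w\|^{-s}\sum_l\exp\Big(-\sum_\nu(r_\nu+s\nu)l_\nu\Big),$$
where $l$ runs over the integer vectors with $\sum l_\nu=u+O(1)$ for which $D\neq\emptyset$. The first assertion now follows from (\ref{num}). For $i=6$ and $s=3$, the coefficients $r_\nu+3\nu$ are $0,1,2$ for $\nu=-\frac43,-\frac13,\frac23$, so the sum is bounded. If $w$ is not $u$-resonant, then $u_{-4/3}(\beta)\le u/2$ for all $\beta\in I$. Hence $l_{-1/3}+l_{2/3}\ge u/2-O(1)$, and the sum is $O(e^{-u/2})$. \qed

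\begin{prop}\label{moment}
We have $\int_\TT F(g_t(\alpha))\,d\alpha\ll1$, uniformly in $t\ge0$.
\end{prop}

\proof Fix $T$ so large that the first integral of Lemma \ref{contraction}, for $u=T$, is at most $\frac12\|w\|^{-s_i}$ for all $i$. Let $C$ bound the norms of the operators $(a_Tn(\beta))^{\pm1}$ on the $W_i$, for $\beta\in I$. Fix $g$ and $i$.

Suppose that all the $w\in\cC_i\cap W_i(\ZZ)$ with $\|gw\|\le C^2/h_i(g)$ are proportional. Then one and the same vector realizes $h_i(g)$ and all the $h_i(a_Tn(\beta)g)$. So the average of $h_i(a_Tn(\beta)g)^{s_i}$ over $I$ is at most $\frac12h_i(g)^{s_i}$. In the opposite case, Lemma \ref{reduction}(3) and (\ref{num}) give $h_i(a_Tn(\beta)g)^{s_i}\ll F(g)^{59/60}$. Summing over $i$, we get
$$\int_IF(a_Tn(\beta)g)\,d\beta\le\tfrac12F(g)+O\big(F(g)^{59/60}\big)\le\tfrac34F(g)+O(1).$$
Take $g=g_t(\alpha)$, integrate over $\TT$ and use (\ref{cocycle}). The integral $m_t$ of the statement satisfies $m_{t+T}\le\frac34m_t+O(1)$, so it is bounded. \qed

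\subsection{Resonances are rare}
For $w=(z,y,v)\in\cC_6\cap W_6(\ZZ)$ with $z\ne0$, put $\zeta(w)=y/z+\xi$. Then
\begin{equation}\label{orbit}
g_t(\alpha)w=e^{-4t/3}z\,(1,\delta,\gamma(\delta)),\qquad\delta=e^t(\zeta(w)+\alpha).
\end{equation}
We call $w$ {\it special} if $z\ne0$ and $\zeta(w)\in K$. The other integer vectors of $\cC_6$ are {\it ordinary}. Both sets are preserved by $n(K(\ZZ))$.

\begin{lemma}\label{rare}
Fix $C>0$. For $t,u\ge0$, let $E(t,u)$ be the set of $\alpha\in\TT$ for which there is an ordinary $w$ such that $g_t(\alpha)w$ has norm at most $C$ and is $u$-resonant. Then $\mathrm{vol}\,E(t,u)\ll_Ce^{-u/5000}$.
\end{lemma}

\proof We may suppose that $u$ is large. For $\alpha$ and $w$ as in the statement, (\ref{orbit}) gives
\begin{equation}\label{res}
|z|\ll e^{4t/3},\qquad\|e^t(\zeta(w)+\alpha)+\beta\|\le e^{-u/2}\ \text{ for some }\beta\in I.
\end{equation}
Since $\zeta(w)$ is not in the rational subspace $K$, its distance to $K(\RR)$ is $\gg1/|z|$. So $E(t,u)$ is empty unless $t\ge\frac32u-O(1)$. We can thus put
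$$\tau=u/50,\qquad t'=t-\tau\ge0,\qquad\varrho=e^{-49\tau/50}.$$
Divide $\TT$ into cubes of side $\asymp\varrho e^{-t'}$. On each of them $F(g_{t'}(\alpha))$ varies by a bounded factor. By Proposition \ref{moment}, the cubes where it exceeds $e^{\tau/100}$ at the center have total volume $O(e^{-\tau/100})$.

Consider another cube, with center $\alpha_*$, and put $g=g_{t'}(\alpha_*)$. Let $\alpha$ be a point of $E(t,u)$ in this cube, with $w$ and $\beta$ as in (\ref{res}). Put $\kappa=e^{t'}(\alpha_*-\alpha)-e^{-\tau}\beta\in K(\RR)$. Then $\|\kappa\|\ll\varrho$ and, by (\ref{orbit}) and (\ref{res}),
\begin{equation}\label{veronese}
gw=z'\big((1,\kappa,\gamma(\kappa))+O(e^{-25\tau})\big),\qquad0<|z'|\ll e^{4\tau/3}.
\end{equation}
The vectors $(1,\kappa,\gamma(\kappa))$ lie in the real points of $L=\CC\oplus K\oplus\gamma(S^2K)$, which has dimension $d=5+m\le15$. So the wedge product of any $d$ vectors (\ref{veronese}) has norm
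$$\ll e^{4d\tau/3}\big(\varrho^{\,4+2m}+e^{-25\tau}\big)\ll e^{-\tau/3}.$$
Here we used $m\ge5$, which gives $\frac43(5+m)-\frac{49}{50}(4+2m)<-\frac13$. On the other hand, by Lemma \ref{reduction}(1) and Minkowski's theorem, the wedge product of $d$ independent vectors of $gW_6(\ZZ)$ has norm $\gg h_6(g)^{-d}\ge e^{-\tau/10}$. Hence the vectors $gw$ coming from our cube span a space of dimension less than $d$.

Their orthogonal projections to $L$ are therefore killed by a linear form $\lambda$ of norm one. The polynomial $p(\kappa)=\lambda(1,\kappa,\gamma(\kappa))$ on $K(\RR)$ has degree at most two and norm $\asymp1$. By (\ref{veronese}), it is $O(e^{-25\tau})$ at each of the points $\kappa$ above. Its maximum $\mu$ on the ball of radius $\varrho$ is $\gg\varrho^2$, and its gradient is $O(\mu/\varrho)$ at distance $O(\varrho)$ from the origin. So every point $\alpha$ of $E(t,u)$ in the cube satisfies
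$$|p(e^{t'}(\alpha_*-\alpha))|\ll e^{-25\tau}+\mu e^{-\tau}/\varrho\ll\mu e^{-\tau/50}.$$
By the Remez inequality for quadratic polynomials, this holds on a proportion $O(e^{-\tau/100})$ of the cube. \qed

\subsection{The critical cusp}
For $R\ge1$, the set of {\it major arcs} $\fM(R)\subset\TT$ consists of the points within distance $R/B$ of a rational point of denominator at most $R$.

\begin{prop}\label{tail}
There is an $\eta>0$ such that for all $t\ge0$, $R\ge1$ and every measurable $E\subset\TT\setminus\fM(R)$,
$$\int_EM(g_t(\alpha))\,d\alpha\ll R^{-1}+\mathrm{vol}(E)^\eta.$$
\end{prop}

\proof By Proposition \ref{moment} and H\"older's inequality, $F^{24/25}$ contributes $O(\mathrm{vol}(E)^{1/25})$. It remains to treat $h_6^3$. For $\alpha\in I$, let $w=w(\alpha)$ be a vector that realizes $h_6(g_t(\alpha))$.

\smallskip\noindent{\it Special vectors.} Suppose that $\zeta(w)=-\kappa$, where $\kappa\in K(\QQ)$ has denominator $q$. Since $\gamma$ has no nontrivial zero on $K$, the Nullstellensatz gives $\|\gamma(\kappa)\|_p\ge c_p\|\kappa\|_p^2$ for every prime $p$, with $c_p=1$ for almost all $p$. Hence the denominator of $\gamma(\kappa+\xi)$ is $\gg q^2$. As $z\gamma(\kappa+\xi)$ is integral, we get $|z|\gg q^2$. Moreover $\|\gamma(\delta)\|\asymp\|\delta\|^2$ on $K(\RR)$, so (\ref{orbit}) gives
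$$\|g_t(\alpha)w\|^{-3}\ll B^4q^{-6}(1+B\|\alpha-\kappa\|)^{-6}.$$
There are at most $q^4$ points of denominator $q$ in $\TT$. Summing over $\kappa$ and integrating outside $\fM(R)$, we find a total contribution
$$\ll\sum_{q>R}q^{-2}+\int_{\beta\in K(\RR),\ \|\beta\|>R}\|\beta\|^{-6}d\beta\ll R^{-1}.$$

\smallskip\noindent{\it Ordinary vectors.} We go back in time until $w$ has a competitor. Let $u=u(\alpha)$ be the smallest integer in $[0,t]$ such that some $w'\in\cC_6\cap W_6(\ZZ)$, not proportional to $w$, satisfies $\|g_{t-u}(\alpha)w'\|\le\|g_{t-u}(\alpha)w\|$. If there is no such integer, let $u=\lfloor t\rfloor$. Put $g=g_{t-u}(\alpha)$.

The vector $w$ realizes $h_6$ at time $t-u$ or $t-u+1$, so $\|gw\|\asymp h_6(g)^{-1}$. Moreover $h_6(g)^2\ll h_5(g)$. This is Lemma \ref{reduction}(3) if there is a competitor, and otherwise $g$ lies in a fixed compact set. Since $h_5^{3/2}\le F^{9/10}$, there is a constant $C$ such that $w$ belongs to
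$$\cW_C(g)=\big\{w\text{ ordinary},\ \ \|gw\|\le C/h_6(g),\ \ \|gw\|^{-3}\le CF(g)^{9/10}\big\}.$$
By Lemma \ref{reduction}(1), this set has $O_C(1)$ elements, and they satisfy $\|gw\|\ll_C1$.

Let $U\ge0$. As $\|g_t(\alpha)w\|\ge e^{-4u/3}\|gw\|$, the points of $E$ with $u(\alpha)\le U$ contribute
$$\ll\sum_{u\le\min(U,t)}e^{4u}\int_EF(g_{t-u}(\alpha))^{9/10}d\alpha\ll e^{4U}\mathrm{vol}(E)^{1/10}.$$
The points with $u(\alpha)=u>U$ contribute at most
$$J_u=\int_\TT\ \sum_{w\in\cW_C(g_{t-u}(\alpha))}\|g_t(\alpha)w\|^{-3}\,d\alpha.$$
Replace $\alpha$ by $\alpha+e^{u-t}\beta$ and average over $\beta\in I$. We have $\cW_C(n(\beta)g)\subset\cW_{C'}(g)$ for a constant $C'$. So (\ref{cocycle}) and Lemma \ref{contraction} give
$$J_u\ll\int_\TT F(g_{t-u}(\alpha))^{9/10}\big(e^{-u/2}+\mathbf 1_{E(t-u,u)}(\alpha)\big)\,d\alpha\ll e^{-u/50000},$$
where the last step uses H\"older's inequality, Proposition \ref{moment} and Lemma \ref{rare}. The ordinary vectors thus contribute $O(e^{4U}\mathrm{vol}(E)^{1/10}+e^{-U/50000})$. We conclude by taking $e^{4U}=\mathrm{vol}(E)^{-1/20}$. \qed

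\section{Equidistribution}

Let $\mu_t$ be the image in $Y$ of the Haar measure of $\TT$ by $\alpha\mapsto g_t(\alpha)$.

\begin{prop}\label{equi}
As $t\to\infty$, the measure $\mu_t$ converges weakly to the invariant probability measure on $Y$.
\end{prop}

\proof The family is tight by Proposition \ref{moment}. Let $\mu$ be the limit of a sequence $\mu_{t_j}$, with $t_j\to\infty$. Each $\mu_t$ is the invariant measure on a compact orbit of $n(K(\RR))$, and it is ergodic for a unipotent one-parameter subgroup.

We can therefore apply the theorem of Mozes and Shah \cite[Theorem 1.1]{MS}, which rests on Ratner's measure classification \cite{Rat}. It says that $\mu$ is the homogeneous probability measure on a closed orbit $gL\Gamma$, with $L$ connected, and that it is ergodic for a subgroup generated by unipotent one-parameter subgroups. It also provides elements $\epsilon_j\to1$ of $G(\RR)$ such that $\mu_{t_j}$ is supported on $\epsilon_jgL\Gamma$ for large $j$. The group $L$ is unimodular, and its Lie algebra $\mathfrak l$ is defined over $\QQ$ \cite[Proposition 3.2]{Sha}. Let $p_L\in\wedge^{\dim L}\fg(\ZZ)$ be a Pl\"ucker vector of $\mathfrak l$. It is fixed by $L$.

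Write $a_{t_j}n(\xi)=\epsilon_jgl_j\lambda_j$, with $l_j\in L$ and $\lambda_j\in\Gamma$. The connected group $n(K(\RR))$ is contained in $\lambda_j^{-1}L\Gamma$, hence in $\lambda_j^{-1}L\lambda_j$. So the decomposable vector $p_j=n(\xi)\lambda_j^{-1}p_L$ is killed by $K$. The $p_j$ have bounded denominators, and $a_{t_j}p_j=\epsilon_jgp_L$ is bounded. For large $j$, this forces the components of $p_j$ on the positive eigenspaces of $Z$ to vanish.

Let $p$ be the nonzero component of $p_j$ with the largest eigenvalue. It is killed by $K$, and it is decomposable, being a limit of multiples of $a_tp_j$. By Proposition \ref{invariant} it is fixed by $G$. So it represents an ideal of $\fg$, of dimension $\dim L>0$. Hence $L=G(\RR)$. \qed

\section{Counting rational points}

\subsection{Tamagawa measures}
The cone $\hat X$ carries an invariant volume form $\Omega$, which is homogeneous of degree eight. It defines measures $\tau_{X,\infty}$ on $\hat X(\RR)$ and $\tau_{X,\fin}$ on the set of primitive vectors with coordinates in $\hat\ZZ$. A {\it periodic function} will be a function on $\Delta_+(\ZZ)$ that factors through some $\Delta_+(\ZZ/q\ZZ)$. A star on a sum restricts it to primitive vectors. For $f\in C_c^\infty(\Delta_+(\RR)\setminus\{0\})$ and $\phi$ periodic, we have
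\begin{equation}\label{flag}
\lim_{B\to\infty}B^{-8}\sideset{}{^*}\sum_{x\in\hat X_\ZZ}f(x/B)\phi(x)=\tau_{X,\infty}(f)\,\tau_{X,\fin}(\phi).
\end{equation}
This is the equidistribution of rational points on the flag variety $X$ \cite{FMT,Pey}, lifted to the cone. We recall why it lifts. Strong approximation holds for $Spin_{10}$ and for the stabilizer $SL_5\ltimes\mathbb G_a^{10}$ of a pure spinor. So the primitive vectors in a class modulo $q$ form one orbit of the principal congruence subgroup, and $Spin_{10}(\ZZ)$ permutes these classes transitively. The stabilizer contains a horospherical subgroup, so by the mixing argument of \cite{EMc} each orbit equidistributes towards a multiple of $\tau_{X,\infty}$. This multiple is a ratio of covolumes that does not depend on the class. The total mass is given by \cite{FMT,Pey}.

Let $\ell:\Delta_+\to K^\vee$ be the restriction map. It sends $\Delta_+(\ZZ)$ onto the lattice dual to $K(\ZZ)$, which we identify with $\ZZ^4$. Since $X_K$ is smooth, $\ell|_{\hat X}$ is a submersion along the cone $\hat X_K$. The form $\Omega/d\ell$ on $\hat X_K$ has degree four, and defines measures $\tau_{K,\infty}$ and $\tau_{K,\fin}$. For a Schwartz function $\psi$ on $\RR^4$ of integral one,
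\begin{equation}\label{densities}
R^4\,\tau_{X,\infty}\big(f\cdot\psi(R\ell)\big)\longrightarrow\tau_{K,\infty}(f),\qquad
Q^4\,\tau_{X,\fin}\big(\phi\cdot\mathbf 1_{Q|\ell}\big)\longrightarrow\tau_{K,\fin}(\phi),
\end{equation}
as $R\to\infty$ and $Q\to0$ in $\hat\ZZ$. Moreover the second expression is bounded for all $Q\ge1$. Indeed, by Hensel's lemma each of its local factors is constant as soon as $Q$ is sufficiently divisible by $p$. At almost all $p$, this factor is $(1-p^{-1})p^{-6}\#X_K(\mathbb F_p)$ if $p|Q$, and $(1-p^{-1})p^{-10}\#X(\mathbb F_p)$ otherwise. Both are $1+O(p^{-3/2})$, by the Lefschetz theorem and the Weil conjectures.

\subsection{Codimension four}
For $f$ and $\phi$ as above, put
$$N(B,\phi)=\sideset{}{^*}\sum_{x\in\hat X_\ZZ\cap K^\perp}f(x/B)\phi(x).$$

\begin{theorem}\label{main}
If $K$ is admissible, then $B^{-4}N(B,\phi)\to\tau_{K,\infty}(f)\,\tau_{K,\fin}(\phi)$ as $B\to\infty$.
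\end{theorem}

\proof Let $\phi_d(x)=\phi(dx)$ and $N^\sigma(B,\phi)=\sum_{d\ge1}\sigma_2(d)N(B/d,\phi_d)$. We first prove that
\begin{equation}\label{weighted}
\lim_{B\to\infty}B^{-4}N^\sigma(B,\phi)=\tau_{K,\infty}(f)\sum_{d\ge1}\sigma_2(d)d^{-4}\tau_{K,\fin}(\phi_d).
\end{equation}
By linearity we may suppose that $\phi(x)=e(\langle x,\xi\rangle)$, with $\xi\in\Delta_-(\QQ)$. By orthogonality and Corollary \ref{Phi},
$$B^{-4}N^\sigma(B,\phi)=B^{-4}\int_\TT S(\xi+\alpha)\,d\alpha=\int_\TT\Phi(g_t(\alpha))\,d\alpha.$$
Choose $\chi_0\in C_c^\infty(K(\RR))$ with values in $[0,1]$, equal to one on the unit ball. Its Fourier transform $\psi$ has integral one. Fix an integer $R$, let $Q=R!$, and put
$$\chi(\alpha)=\sum_{\kappa\in Q^{-1}K(\ZZ)}\chi_0\big(B(\alpha-\kappa)/R\big).$$
For large $B$ this is a function on $\TT$ with values in $[0,1]$, equal to one on $\fM(R)$. The volume of its support tends to zero.

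\smallskip\noindent{\it Minor arcs.} Let $\rho_A\in C_c(Y)$ take values in $[0,1]$ and equal one where $F\le A$. By Proposition \ref{equi},
$$\int_\TT(1-\chi(\alpha))\,(\rho_A\Phi)(g_t(\alpha))\,d\alpha\longrightarrow\int_Y\rho_A\Phi.$$
The function $(1-\chi)\cdot((1-\rho_A)\Phi)\circ g_t$ vanishes outside a subset of $\TT\setminus\fM(R)$ of volume $O(1/A)$, by Proposition \ref{moment}. By Proposition \ref{tail}, its integral is $O(R^{-1}+A^{-\eta})$. Letting $A\to\infty$, and using that $\Phi$ has mean zero, we get
$$\limsup_{B\to\infty}\Big|\int_\TT(1-\chi(\alpha))\,\Phi(g_t(\alpha))\,d\alpha\Big|\ll R^{-1}.$$

\smallskip\noindent{\it Major arcs.} We have
$$\int_\TT\chi(\alpha)e(\langle x,\alpha\rangle)\,d\alpha=Q^4\,\mathbf 1_{Q|\ell(x)}\,(R/B)^4\,\psi(R\ell(x)/B).$$
Sort the vectors $x$ by their content $d$ and apply (\ref{flag}) for each $d$. Since $\sum\sigma_2(d)d^{-8}$ converges, $B^{-4}\int_\TT\chi(\alpha)S(\xi+\alpha)\,d\alpha$ tends to
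$$R^4\,\tau_{X,\infty}\big(f\cdot\psi(R\ell)\big)\sum_{d\ge1}\sigma_2(d)d^{-8}\,Q^4\,\tau_{X,\fin}\big(\phi_d\cdot\mathbf 1_{Q|d\ell}\big).$$
Apply (\ref{densities}) with $Q/\gcd(Q,d)$ in place of $Q$. It shows that $Q^4\tau_{X,\fin}(\phi_d\cdot\mathbf 1_{Q|d\ell})$ is $O(d^4)$, and tends to $d^4\tau_{K,\fin}(\phi_d)$ as $R\to\infty$. Now (\ref{weighted}) follows by dominated convergence.

\smallskip\noindent{\it Primitive vectors.} Let $\sigma'$ be the inverse of $\sigma_2$ for Dirichlet convolution, so that $|\sigma'(j)|\le\sigma_2(j)\ll j^2$. Then
$$N(B,\phi)=\sum_{j\ge1}\sigma'(j)N^\sigma(B/j,\phi_j).$$
There are only finitely many functions $\phi_j$, and $N^\sigma(B,\phi_j)$ vanishes for small $B$. So (\ref{weighted}) gives $N^\sigma(B,\phi_j)\ll B^4$ for all $B>0$ and all $j$. We can therefore pass to the limit term by term. As $\sigma'*\sigma_2$ is the unit, only $\tau_{K,\infty}(f)\tau_{K,\fin}(\phi)$ remains. \qed

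\medskip\noindent{\it Proof of the Theorem of the Introduction.} Theorem \ref{main} says that the measures
$$B^{-4}\sideset{}{^*}\sum_{x\in\hat X_\ZZ\cap K^\perp}\delta_{(x/B,\,x)}$$
converge vaguely to $\tau_{K,\infty}\otimes\tau_{K,\fin}$. By dyadic summation, the vectors with $\|x\|\le\epsilon B$ have mass $O(\epsilon^4)$.

An adelic metric defines a continuous function $\prod_v\|x\|_v$ on this product space, which is homogeneous of degree one in the real variable. Its level sets have measure zero. So we can integrate any continuous function on the adelic space of $X_K$ over the region where $\prod_v\|x\|_v\le1$. Integration along the fibers of $\hat X_K\to X_K$ yields Peyre's local measures, multiplied by $2/4$ at the real place and by the convergence factor $1-p^{-1}$ at $p$. Each rational point has two primitive lifts, so the limit measure is one quarter of the Tamagawa measure. This is Peyre's prediction for a variety of Picard rank one and index four.

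Finally $X_K$ meets every rational $\PP^4$ of $X$. Hence it has a rational point, and $\tau_H(X_K)>0$. \qed

\subsection{Smaller codimension}

\begin{coro}\label{small}
Let $K_0\subset\Delta_-$ be a rational subspace of dimension $k\in\{1,2,3\}$ that belongs to the open $Spin_{10}$-orbit of $G(k,\Delta_-)$. Then
$$\#\{x\in X_{K_0}(\QQ),\ H(x)\le B\}\sim\frac1{8-k}\,\tau_H(X_{K_0})\,B^{8-k},$$
and these points equidistribute.
\end{coro}

\proof The subspaces contained in an admissible one form a nonempty invariant open subset of $G(k,\Delta_-)$. So $K_0$ is contained in an admissible $K$, which we can choose to be rational. Let $\TT_0\subset\TT$ be the corresponding subtorus. The weighted count, divided by $B^{8-k}$, is now $B^{k-4}\int_{\TT_0}\Phi\circ g_t$.

Let $E$ be the $1/B$-neighborhood in $\TT$ of $\TT_0\setminus\fM(2R)$. It is disjoint from $\fM(R)$, and its volume tends to zero. Since $M\circ g_t$ varies by a bounded factor over distances $1/B$, Proposition \ref{tail} gives
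$$B^{k-4}\int_{\TT_0\setminus\fM(2R)}|\Phi\circ g_t|\ll\int_EM\circ g_t\ll R^{-1}+o(1).$$
For large $B$, the arcs of $\fM(2R)$ that meet $\TT_0$ are centered on $\TT_0$. The rest of the argument is unchanged, with $k$ equations instead of four, and $d^{k-8}$ instead of $d^{-4}$ in (\ref{weighted}). \qed

\section{Appendix. The theta function of $E_6$}

We derive Proposition \ref{theta} from known results. In \cite{GMV,FKP,GKP} the function $\theta$ is the Eisenstein series attached to $\alpha_1$ at the point $3/2$, their parameter being half of ours.

\subsection{Growth}
Let $\Lambda$ be the completed zeta function and $c(s)=\Lambda(s)/\Lambda(s+1)$. In Langlands' formula for the constant term along the Borel subgroup, the terms are indexed by the $27$ order ideals in the poset of roots of $\fg_1$. The coefficient attached to an ideal is $\prod c(s-\mathrm{ht}\,\beta)$, where $\beta$ runs over its roots.

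There is one root of each height $1,2,3$, and there are two of height $4$. At $s=3$, the root of height two gives a simple pole, and each root of height four gives a simple zero. The other factors are finite and nonzero, and $c(0)=-1$. So the ideals containing both roots of height four do not contribute. The seven remaining ideals give the characters $a^{-\lambda}$, for
$$\lambda=3\omega_1,\quad2\omega_3-\omega_1,\quad\omega_4\ \text{(twice)},\quad2\omega_2,\quad2\omega_5-\omega_6,\quad3\omega_6.$$
The two poles at $\omega_4$ cancel and leave a factor of degree one in $\log a$. The other characters have constant coefficients.

On a Siegel set, an automorphic form is bounded by a constant times the sum of its cuspidal exponents, each multiplied by the power of the logarithm with which it occurs \cite[Lemma I.4.1]{MW}. For $\theta$ all the cuspidal exponents come from the Borel subgroup. Hence
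$$|\theta|\ll h_1^3+h_3^2/h_1+h_4(1+|\log F|)+h_2^2+h_5^2/h_6+h_6^3.$$
By Lemma \ref{reduction}(2), $h_3^2/h_1\ll h_1^3$ and $h_5^2/h_6\ll h_6^3$. Moreover $h_1^3\le F^{24/25}$, $h_2^2\le F^{22/25}$ and $h_4\le F^{21/25}$. This proves that $|\theta|\ll M$. For each $\lambda$ above, $2\rho-\lambda$ has positive coordinates on the simple roots, where $2\rho$ is the sum of the positive roots. So $\theta$ is integrable.

\subsection{Fourier expansion}
Since $\theta$ is minimal, \cite[Theorem A]{GGKPS} describes its Fourier coefficient along $\Delta_-$ at a frequency $x\ne0$. It vanishes unless $x$ is pure, in which case it is a translate, by an element of the Levi subgroup, of a Whittaker coefficient supported on the simple root $\alpha_1$.

These Whittaker coefficients are computed in \cite[Appendix A.1]{FKP}; see also \cite{GKP}. They are those of the $SL_2$-Eisenstein series obtained by summing $\|gw\|^{-3}$ over the primitive vectors, up to sign, in the span of the two highest weight spaces of $W_1$. This is also visible on the list above: the first two characters form the constant term of that series, and the other ones are orthogonal to $\alpha_1$.

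The group $Spin_{10}(\ZZ)$ is transitive on primitive pure spinors. So for such a spinor $x$, the terms of $\theta(a_tn(\alpha))$ indexed by the nonzero multiples of $x$ are the nonconstant Fourier modes of
$$\frac1{\zeta(3)}\sum_{j\ge1}\sum_{z\in\ZZ}\Big(B^{2/3}\|jx\|^2+B^{8/3}\big(z+j\langle x,\alpha\rangle\big)^2\Big)^{-3/2}.$$
Apply Poisson summation in $z$, with
$$\int_\RR(A^2+z^2)^{-3/2}e(nz)\,dz=4\pi|n|\,\mathrm K_1(2\pi|n|A)/A\qquad(n\neq0).$$
The pair $(j,n)$ contributes $4\pi\zeta(3)^{-1}B^{-4}n^2\,\mathrm K_1(2\pi\|njx/B\|)/\|njx/B\|$ to the frequency $njx$. Summing over the factorizations of the content gives the expansion of Proposition \ref{theta}.

\end{document}
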